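\documentclass{lmcs}

\usepackage{amssymb}
\usepackage{array}
\usepackage{booktabs}
\usepackage{hyperref}

\newcommand{\A}{\mathfrak{A}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\C}{\mathfrak{C}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\qr}{\operatorname{qr}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\live}{\mathsf{live}}
\newcolumntype{L}[1]{>{\raggedright\arraybackslash}p{#1}}

\begin{document}

\title[Equi-variable homomorphism preservation with order]
{Equi-variable homomorphism preservation for order-invariant first-order logic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how many first-order variables are needed to define a
homomorphism-preserved property of finite structures when a linear order is
available.  We prove that every order-invariant sentence with $k$ variables
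that is preserved under homomorphisms is equivalent to an order-free
existential-positive sentence with $k$ variables.  It follows that, on ordered
structures, the existence of a homomorphism from a fixed pattern is definable
with $t+1$ variables and no fewer, where $t$ is the treewidth of the core of
the pattern.  For general patterns, the best earlier lower bound was
$\Omega(t/\log t)$.  The proof is combinatorial, and one step adapts the disjoint-copy
reset argument that Ding used for the fluted fragment.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

A first-order sentence may reuse its variables, and the number of distinct
variables is one of the basic measures of its complexity.  Over finite
structures this measure is sensitive to the presence of a linear order.  For
example,
\[
  \exists x\exists y\bigl(x<y\wedge\exists x(y<x\wedge\exists y\;x<y)\bigr)
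\]
says that there are at least four elements.  The same device expresses ``at
least $n$ elements'' with two variables, although $n$ variables are needed
without the order.  Lower bounds that survive the addition of an order are
hard to obtain, because the order destroys the symmetries on which pebble-game
arguments usually rely.  Immerman called for methods that prove such
bounds~\cite{Immerman1982}.  Dawar surveyed the question of how many variables
are needed on ordered structures, with $k$-clique as the test case, and showed
that existential sentences need $k$ variables for it~\cite{Dawar2005}.

Rossman proved that $k$-clique needs at least $k/4$ variables, even with
arbitrary numerical predicates~\cite{RossmanClique2008}.  A preprint of He
presents an argument for the exact value $k$~\cite{He2015}; nothing below
depends on it.  For a general pattern $G$, the natural upper bound for coloured
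subgraph isomorphism is $\tw(G)+1$ variables.  The circuit lower bound of Li,
Razborov, and Rossman implies that $\Omega(\tw(G)/\log\tw(G))$ variables are
necessary, and they conjectured that the logarithm can be removed from the
circuit bound~\cite{LiRazborovRossman2017}.  Their method concerns random
inputs, and it cannot close the gap.  On such inputs $k/4+O(1)$ variables and
an order suffice for $k$-clique~\cite{Rossman2012}, and for some patterns the
average-case exponent is $o(\tw(G))$~\cite{Rosenthal2021}.

These questions have a counterpart in preservation theory.  Over finite
structures, a first-order sentence is preserved under homomorphisms exactly
when it has an existential-positive equivalent~\cite{Rossman2008}.  Without an
order, passing to this equivalent costs no additional variables.  This is due
to Gr\"adel and Rosen for two variables~\cite{GradelRosen1999}, and it follows
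in general from work of Bova and Chen~\cite{BovaChen2019} or from Rossman's
equirank theorem~\cite{Rossman2025}.  The latter proof uses
Cai--F\"urer--Immerman structures, whose automorphisms do not survive an order.
An earlier proof by Rossman goes through circuits and so tolerates an order,
but it does not retain the resources of the sentence~\cite{Rossman2017}.

This paper settles the ordered case.  Our main result is that a
homomorphism-preserved order-invariant sentence with $k$ variables has an
order-free existential-positive equivalent with $k$ variables.  In other words,
a linear order never saves a variable in the definition of a union of
conjunctive queries, even when negation and universal quantification are also
allowed.  As a consequence, coloured subgraph isomorphism needs exactly
$\tw(G)+1$ variables on ordered graphs, for every pattern $G$.

One step of the proof draws on Ding's homomorphism preservation theorem for the fluted
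fragment~\cite{Ding2026}.  There a model is placed beside many disjoint copies
of a bounded-rank approximation of itself.  A move that leaves the current
configuration is answered by a \emph{reset} to an unused copy, and the model
thereby becomes invisible.  We use this idea globally:
with ordered sums of products in place of Ding's forests, it shows that the
sentence has finitely many minimal models.  The main construction of the paper is local, and it
loosely resembles such a reset.  Vertices are labelled trees, and a node
that enters an unused interval of the order is reset to a substitute.  The
substitute reproduces the adjacencies that the rest of the game can see, but it
belongs to no solution.  A bramble then transfers the construction from cliques
to arbitrary patterns.

Three further debts should be recorded.  Spending one layer of a structure on
each quantifier is familiar from restriction arguments for
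circuits~\cite{Hastad1986}, and it also appears in the abstractions
of~\cite{He2015}.  Spreading each vertex of one pattern over a connected subset
of another is the embedding technique of Marx~\cite{Marx2010}.  The passage
from lower bounds to preservation by way of minimal cores follows
Rossman~\cite{Rossman2017,Rossman2025}.  Table~\ref{tab:overview} places our
results among the earlier ones.

\begin{table}[ht]
\centering
\small
\renewcommand{\arraystretch}{1.12}
\begin{tabular}{@{}L{0.29\textwidth}L{0.42\textwidth}L{0.22\textwidth}@{}}
\toprule
\textbf{Topic} & \textbf{Result} & \textbf{Source}\\
\midrule
Homomorphism preservation, no order
  & Holds with no additional variables
  & \cite{GradelRosen1999,BovaChen2019,Rossman2025}\\
Homomorphism preservation, fluted fragment
  & Holds with no additional quantifier rank
  & \cite{Ding2026}\\
$k$-clique, with order
  & At least $k/4$ variables; exactly $k$ according to a preprint
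  & \cite{RossmanClique2008,He2015}\\
Arbitrary pattern $G$, with order
  & $\Omega(\tw(G)/\log\tw(G))$ variables
  & \cite{LiRazborovRossman2017}\\
Homomorphism preservation, with order
  & Holds with no additional variables
  & Theorem~\ref{thm:main}\\
Arbitrary pattern $G$, with order
  & Exactly $\tw(G)+1$ variables
  & Corollaries~\ref{cor:queries} and~\ref{cor:subgraph}\\
\bottomrule
\end{tabular}
\caption{Preservation theorems and variable bounds over finite structures.}
\label{tab:overview}
\end{table}

\noindent\textbf{Structure of the paper.}
Section~\ref{sec:prelim} introduces notation and reduces structures to coloured
graphs.  Section~\ref{sec:basis} obtains a finite basis by the disjoint-copy
argument.  Section~\ref{sec:hiding} constructs the ordered graphs that hide a
clique and proves the local reset lemma.  Section~\ref{sec:hpt} extends the
construction to all patterns, proves the preservation theorem, and derives the
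exact bounds.

\section{Preliminaries}\label{sec:prelim}

We first recall the standard facts that we use, and then introduce the coloured
graphs in which all constructions take place.

\subsection{Order-invariant sentences and canonical queries}

Fix a finite relational signature $\sigma$ without nullary symbols.  All
$\sigma$-structures are finite and non-empty.  Graphs are finite and simple,
and they may be empty.  A \emph{clique} is a set of vertices any two of which
are equal or adjacent.  We put $[n]:=\{1,\ldots,n\}$, and we write $\A\to\B$ if
there is a homomorphism from $\A$ to $\B$.

First-order formulas may use equality.  A sentence \emph{has $k$ variables} if
at most $k$ distinct variables occur in it, and $\qr$ denotes quantifier rank.
An \emph{existential-positive} sentence is built from $\sigma$-atoms and truth
constants by $\wedge$, $\vee$, and $\exists$; in particular, it does not mention
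an order.

\begin{defi}[Order invariance]\label{def:invariant}
A first-order sentence $\varphi$ over $\sigma\cup\{<\}$ is
\emph{order-invariant} if, for every $\sigma$-structure $\A$, its truth value in
$(\A,<)$ is the same for all linear orders $<$ on the domain of $\A$.  We then
write $\A\models\varphi$ if this value is true.  Such a sentence is
\emph{preserved under homomorphisms} if $\A\models\varphi$ and $\A\to\B$ imply
$\B\models\varphi$.
\end{defi}

We write $\equiv_r$ for agreement on sentences of rank at most $r$, and
$\equiv_r^k$ for agreement on those that also have $k$ variables.  These
relations are characterised by the $r$-round Ehrenfeucht--Fra\"iss\'e game and
the $r$-round $k$-pebble game~\cite{Libkin2004}.  For ordered structures, let
$X\oplus Y$ be the disjoint union in which $X$ precedes $Y$, and let $nX$ be
the sum of $n$ copies of $X$.  We use two standard consequences of the game.
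First, replacing a summand by an $\equiv_r$-equivalent one yields an
$\equiv_r$-equivalent sum, also when the summand has a distinguished element.
Second, $nX\equiv_r n'X$ whenever $n,n'\geq2^r$.

The \emph{Gaifman graph} of $\C$ joins two distinct elements if they occur in a
common tuple of a relation.  The treewidth $\tw(\C)$ and the tree-depth
$\td(\C)$ are those of this graph.  Tree-depth is $0$ for the empty graph, is
monotone under subgraphs, takes the maximum over disjoint unions, and grows by
at most one when a vertex is added.

\begin{prop}[Canonical queries~\cite{DalmauKolaitisVardi2002,Rossman2008}]
\label{prop:canonical}
Let $\C$ be a $\sigma$-structure.  The class of all $\B$ with $\C\to\B$ is
defined by an existential-positive sentence with $\tw(\C)+1$ variables.  It is
also defined by an existential-positive sentence of rank at most $\td(\C)$.
\end{prop}

A structure is a \emph{core} if all its endomorphisms are automorphisms.  Every
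structure is homomorphically equivalent to one of its substructures that is a
core, and this core is unique up to isomorphism.

\begin{defi}[Basis]\label{def:basis}
A \emph{basis} of an order-invariant sentence $\varphi$ is a finite set
$\mathcal B$ of cores such that there is no homomorphism between distinct
members of $\mathcal B$, and such that $\A\models\varphi$ if and only if
$\C\to\A$ for some $\C\in\mathcal B$.
\end{defi}

\subsection{Coloured graphs}

Let $G$ be a graph.  A \emph{$G$-graph} is a graph $X$ together with a
homomorphism $\col:X\to G$.  We regard it as a structure with the edge relation
and one unary predicate for each colour.  Vertices of the same colour are never
adjacent.  A \emph{morphism} of $G$-graphs is a colour-preserving homomorphism.
A \emph{section} of $X$ is a homomorphism $s:G\to X$ with
$\col\circ s=\mathrm{id}$.  Deciding whether a $G$-graph has a section is the
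\emph{coloured subgraph isomorphism problem} for $G$.

Suppose that $G$ is the Gaifman graph of $\C$ and that $X$ is a non-empty
$G$-graph.  The $\sigma$-structure $X[\C]$ has the vertices of $X$ as its
domain, and $R(x_1,\ldots,x_t)$ holds in it if and only if
\[
  \C\models R(\col x_1,\ldots,\col x_t)
  \quad\text{and}\quad
  \{x_1,\ldots,x_t\}\text{ is a clique of }X.
\]

\begin{lem}\label{lem:coloured}
Let $G$ be the Gaifman graph of $\C$, and let $X,Y$ be non-empty $G$-graphs.
\begin{enumerate}[label=\textup{(\roman*)}]
  \item We have $X[\C]\to\C$ and $\td(X[\C])\leq\td(X)$.  A morphism from $X$
  to $Y$ is a homomorphism $X[\C]\to Y[\C]$.
  \item If $X$ has a section, then $\C\to X[\C]$.  The converse holds when $\C$
  is a core.
  \item If $X$ and $Y$ are ordered and $X\equiv_rY$, then
  $(X[\C],<)\equiv_r(Y[\C],<)$.  The same holds for $\equiv_r^k$.
\end{enumerate}
\end{lem}

\begin{proof}
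The colouring is a homomorphism $X[\C]\to\C$, the Gaifman graph of $X[\C]$ is a
subgraph of $X$, and morphisms preserve colours and cliques.  This gives (i).

The entries of a tuple of $\C$ form a clique of $G$, so every section is a
homomorphism $\C\to X[\C]$.  Conversely, let $\C$ be a core and let
$h:\C\to X[\C]$.  Then $\col\circ h$ is an automorphism of $\C$, so
$s:=h\circ(\col\circ h)^{-1}$ is a homomorphism with $\col\circ s=\mathrm{id}$.
Adjacent vertices of $G$ occur in a common tuple.  Their images under $s$ are
therefore distinct members of a clique, and $s$ is a section.

For (iii), each relation of $X[\C]$ is defined in $X$ by a quantifier-free
formula that depends only on $\C$.  Substituting these formulas for atoms
changes neither the rank nor the variables of a sentence.
\end{proof}

\section{A finite basis from disjoint copies}\label{sec:basis}

This section shows that every homomorphism-preserved order-invariant sentence
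has a basis.  We follow the transfer chain of~\cite{Ding2026}: a structure with
a section is added to many copies of structures that map to a forest-like one,
and the addition cannot be detected.  Outside the fluted fragment, the added
structure must have a substitute for every possible first move.  We arrange
this by taking a product with one factor for each colour.

\begin{lem}[Disjoint-copy lemma]\label{lem:copies}
For every graph $G$ and every $r\geq0$ there are ordered $G$-graphs $A,B$ and a
$G$-graph $F$ such that $A$ has a section, $A\equiv_rB$, there is a morphism
from $B$ to $F$, and $\td(F)\leq r$.
\end{lem}

\begin{proof}
We use induction on $r$, simultaneously for all $G$.  If $r=0$ or $G$ is empty,
take $A:=G$ with any order and let $B,F$ be empty.  Now let $r\geq1$ and let
$G$ be non-empty.

\paragraph{Cones.}
For each vertex $v$ of $G$, take the three graphs given by the induction
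hypothesis for $G-v$ and $r-1$.  Add to each of them a vertex $a_v$ of colour
$v$, adjacent to every vertex whose colour is a neighbour of $v$.  In the two
ordered graphs, make $a_v$ the least element.  Call the results $A_v,B_v,F_v$.
Then $A_v$ has a section, there is a morphism from $B_v$ to $F_v$, we have
$\td(F_v)\leq r$, and
\begin{equation}\label{eq:cone}
  (A_v,a_v)\equiv_{r-1}(B_v,a_v).
\end{equation}
Moreover, $a_v$ is the only vertex of colour $v$ in $A_v$ and in $B_v$.

\paragraph{Products.}
Let $\Pi$ be the $G$-graph whose vertices are the families $(x_u)_{u\in V(G)}$
with $x_u\in A_u$ in which all $x_u$ have the same colour.  Two families are
adjacent if they are adjacent in every coordinate, and the order is
lexicographic.  Sections of the factors combine to a section of $\Pi$.  Define
$\Pi_v$ in the same way, with $B_v$ in place of $A_v$ in coordinate $v$.
Projection to that coordinate gives morphisms $\Pi_v\to B_v\to F_v$.

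A vertex $x$ of colour $v$ in $\Pi$ has $x_v=a_v$, so it is also a vertex of
$\Pi_v$.  We claim that
\begin{equation}\label{eq:product}
  (\Pi,x)\equiv_{r-1}(\Pi_v,x).
\end{equation}
Duplicator follows a strategy for~\eqref{eq:cone} in coordinate $v$ and copies
all other coordinates.  The answers are vertices because the strategy preserves
colours.  They are winning because equality, order, and adjacency in a product
are determined by the same relations in its factors.  As $\Pi$ has vertices of
every colour, it also follows that $\Pi\equiv_{r-1}\Pi_v$ for all $v$.

\paragraph{Copies.}
Let $\Sigma$ be the ordered sum of all $\Pi_v$, and put
\[
  A:=2^r\Sigma\oplus\Pi\oplus2^r\Sigma,
  \qquad
  B:=2^r\Sigma\oplus2^r\Sigma,
  \qquad
  F:=\biguplus_{v}F_v.
\]
Only $A\equiv_rB$ remains to be checked.  View $A$ and $B$ as sums of copies of
$\Pi$ and of the $\Pi_v$.  A first move in a copy of $\Sigma$ is answered by the
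corresponding vertex on the other side.  A first move $x\in\Pi$ of colour $v$ is
answered by $x\in\Pi_v$, taken in the last copy of $\Sigma$ in the left half of
$B$.

In either case the two pointed summands are $\equiv_{r-1}$-equivalent,
by~\eqref{eq:product} in the second case.  The numbers of summands to their left
are equal or both at least $2^{r-1}$, and the same is true on their right.  All
summands are $\equiv_{r-1}$-equivalent to one another.  The two pointed sums are
therefore $\equiv_{r-1}$-equivalent, as required.
\end{proof}

\begin{cor}[Finite basis]\label{cor:basis}
Every order-invariant sentence $\varphi$ that is preserved under homomorphisms
has a basis.  Its members have tree-depth at most $r:=\max\{1,\qr(\varphi)\}$.
\end{cor}

\begin{proof}
Let $\C\models\varphi$, and apply Lemma~\ref{lem:copies} to the Gaifman graph of
$\C$.  Since $r\geq1$ and $A$ is non-empty, $B$ and $F$ are non-empty.
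Lemma~\ref{lem:coloured} gives the chain
\[
  \C\longrightarrow A[\C]\equiv_rB[\C]\longrightarrow F[\C]\longrightarrow\C,
\]
where the equivalence takes the orders into account.  Hence $F[\C]$ is a model
of $\varphi$ that has tree-depth at most $r$ and maps to $\C$.

There are only finitely many inequivalent sentences of rank at most $r$.  By
Proposition~\ref{prop:canonical}, the structures of tree-depth at most $r$
therefore fall into finitely many homomorphic equivalence classes.  Take one
core from each class that consists of models of $\varphi$, and keep those that
are minimal with respect to $\to$.  They form a basis.
\end{proof}

\section{Hiding a clique in an ordered graph}\label{sec:hiding}

Let $S$ be a finite set of at least two \emph{sorts}, and let $K_S$ be the
complete graph on $S$.  A section of a $K_S$-graph is a clique with one vertex
of each sort.  Fix $m\geq1$ and $r\geq0$.  Call a set of vertices \emph{small} if
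it has at most $m$ elements and omits at least one sort.  We show that a section
can be hidden from a player who only ever holds a small set.

\begin{thm}[Hidden clique]\label{thm:hiding}
There are ordered $K_S$-graphs $H^1$ and $H^0$ such that $H^1$ has a section and
$H^0$ has none, together with sets $Z_0,\ldots,Z_r$ of partial isomorphisms from
$H^1$ to $H^0$ that satisfy the following conditions.
\begin{itemize}
  \item \emph{Restriction.}  The empty map belongs to $Z_r$, and each $Z_j$ is
  closed under restriction.
  \item \emph{Forth.}  If $j<r$, $f\in Z_{j+1}$, and $X\supseteq\dom f$ is
  small, then $f$ has an extension in $Z_j$ with domain $X$.
  \item \emph{Back.}  If $j<r$, $f\in Z_{j+1}$, and $X\supseteq\im f$ is small,
  then $f$ has an extension in $Z_j$ with image $X$.
\end{itemize}
\end{thm}

A vertex will be a tree of depth $r$ whose inner nodes are live, are blank, or
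carry a rule.  Adjacency is decided at the least depth at which one of the two
trees has a node that is not live.  The graphs $H^1$ and $H^0$ differ only where
there is no such depth.  Every rule forbids edges to one sort, so a vertex that
carries a rule lies in no section.  With $j+1$ rounds left, we replace newly met
live nodes of depth $j$ by a rule that tabulates the required adjacencies and
forbids an omitted sort.  The trees branch so widely that the tables cannot name
a whole vertex of that sort.

\subsection{Faithful maps of linear orders}

Identify a finite linear order $O$ with $[|O|]$, and call $0$ and $|O|+1$ its
\emph{sentinels}.  Every partial map on $O$ is understood to fix the sentinels.
For $\Delta\geq1$, a partial map $f$ is \emph{$\Delta$-faithful} if
\[
  \min\{y-x,\Delta\}=\min\{f(y)-f(x),\Delta\}
\]
whenever $x<y$ are sentinels or elements of $\dom f$.  It suffices to check this
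for consecutive such $x,y$.  A faithful map is strictly increasing.
Restrictions, inverses, and compositions of $\Delta$-faithful maps are
$\Delta$-faithful, and faithfulness persists when $\Delta$ is decreased.
Products of linear orders are ordered lexicographically.

\begin{lem}\label{lem:faithful}
Let $O,O'$ be finite linear orders.
\begin{enumerate}[label=\textup{(\roman*)}]
  \item A $2\Delta$-faithful map on $O$ has a $\Delta$-faithful extension to any
  one further element.
  \item Let $f$ be $\Delta$-faithful on $O$, and for each $x\in\dom f$ let $f_x$
  be $\Delta$-faithful on $O'$.  Then $(x,d)\mapsto(f(x),f_x(d))$ is
  $\Delta$-faithful on $O\times O'$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), let the new element $z$ lie between consecutive members $x<y$ of the
domain with its sentinels.  If $y-x<2\Delta$ or $z-x<\Delta$, send $z$ to
$f(x)+(z-x)$.  Otherwise, if $y-z<\Delta$, send it to $f(y)-(y-z)$.  In the
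remaining case send it to $f(x)+\Delta$.  Both new truncated distances are
preserved in each case.

For (ii), pairs with the same first coordinate are handled by $f_x$.  If $x<y$,
the distance from $(x,d)$ to $(y,e)$ is
\[
  (|O'|+1-d)+(y-x-1)|O'|+(e-1).
\]
It is at least $\Delta$ as soon as one of $|O'|+1-d$, $y-x$, and $e$ is at least
$\Delta$, and in that case the same holds for the images.  Otherwise all three
numbers are preserved exactly.  The sentinels are covered by treating them as
the fixed pairs $(0,|O'|)$ and $(|O|+1,1)$.
\end{proof}

The next lemma provides the unused copies to which points will be reset.

\begin{lem}[Relocation]\label{lem:relocation}
Let $n,\Delta\geq1$ and $K:=n\Delta$.  Let $\mathsf u$ be a word in which every
position is blank or carries a label from a non-empty set $\Lambda$.  Suppose
that every label occurs, and that every labelled position is immediately
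preceded and followed by $K$ blanks.  Let $Y$ be a set of at most $n$ positions
of $\mathsf u^{2n+3}$, and prescribe a label $\ell(y)$ for each non-blank
$y\in Y$.  Then there is a $\Delta$-faithful map with domain $Y$ that sends
blank positions to blank positions and each non-blank $y$ to a position labelled
$\ell(y)$.
\end{lem}

\begin{proof}
Cut the set consisting of $Y$ and the sentinels into \emph{clusters} at every
gap of length at least $\Delta$.  No cluster contains both sentinels, because
the word is longer than $2K\geq(n+1)\Delta$.  Thus a cluster has at most $n+1$
elements and diameter less than $K$.  It contains at most one labelled position,
and none if it contains a sentinel.

Fix the two clusters of the sentinels; their positions lie in the first and last
copies of $\mathsf u$.  Translate the $i$th of the remaining clusters into copy
number $2i+1$.  If it has a labelled position $y$, let $y$ land on the label
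$\ell(y)$, so that the rest of the cluster lands on blanks.  Otherwise place it
in a run of $K$ blanks.  Distances inside clusters are unchanged, and the images
of distinct clusters are separated by a whole copy of $\mathsf u$, which is
longer than $\Delta$.
\end{proof}

\subsection{The graphs \texorpdfstring{$H^1$ and $H^0$}{H1 and H0}}

Put $n_0:=m$ and $\Delta_0:=1$.  For $j<r$, put
\[
  s_j:=n_j^2,\qquad
  b_j:=n_js_j+1,\qquad
  n_{j+1}:=n_j(b_j+s_j),\qquad
  \Delta_{j+1}:=2^{n_{j+1}}\Delta_j.
\]
The \emph{addresses} of depth $j$ form the set
$T_j:=[b_0]\times\cdots\times[b_{j-1}]$, where $T_0$ contains only the empty
sequence.  The \emph{slots} of depth $j$ form the set $W_j:=S\times T_j$, on
which we fix a linear order.

\begin{defi}[Rule]\label{def:rule}
Let $j<r$.  The \emph{tags} of depth $j$ are the elements of $[n_j^2+n_j+1]$.  A
\emph{rule} of depth $j$ is a tuple $(w,\gamma,\Gamma,\tau)$ consisting of
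\begin{itemize}
  \item a \emph{barred sort} $w\in S$;
  \item a tag $\gamma$, and a \emph{yield set} $\Gamma$ of at most $n_j$ tags;
  \item a \emph{table} $\tau$, which is a set of unordered pairs
  $\{(u,I),(v,J)\}$ with distinct $u,v\in S$ and $I,J\subseteq[s_j]$.
\end{itemize}
\end{defi}

There are finitely many rules of each depth.  Let $\mathsf w_j$ be a word that
lists the symbol $\live$ and all rules of depth $j$, with $n_j\Delta_j$ blanks
before and after each of them.

\begin{defi}[Point]\label{def:point}
Define linear orders $O_j$ and $P_j:=W_j\times O_j$ by downward recursion.  The
order $O_r$ has one element, and for $j<r$,
\[
  D_j:=[2n_j+3]\times P_{j+1}^{s_j}\times[|\mathsf w_j|],
  \qquad
  O_j:=O_{j+1}^{b_j}\times D_j.
\]
The elements of $P_j$ are the \emph{points} of depth $j$.  For $j<r$, a point
has the form
\[
  p=\bigl((u,\nu),\,(c_1,\ldots,c_{b_j}),\,(t,(\pi_1,\ldots,\pi_{s_j}),z)\bigr).
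\]
Its \emph{slot} is $(u,\nu)$.  Its \emph{children} are the points
$((u,\nu i),c_i)\in P_{j+1}$ for $i\in[b_j]$, and its \emph{probes} are
$\pi_1,\ldots,\pi_{s_j}\in P_{j+1}$.  Its \emph{letter} is the $z$th symbol of
$\mathsf w_j$; accordingly $p$ is blank, is live, or carries a rule.  The
\emph{block} of $p$ is the set of points with the same slot and the same
children.
\end{defi}

Each block is a copy of $D_j$.  If we label its non-blank points by their probes
and their letter, it becomes a word of the form considered in
Lemma~\ref{lem:relocation}, with $n=n_j$ and $\Delta=\Delta_j$.

A \emph{$j$-vertex} of sort $u$ is a set $x\subseteq P_j$ that has exactly one
point in each slot $(u,\nu)$ with $\nu\in T_j$, and no other points.  For $j<r$,
the children of its points form a $(j+1)$-vertex $x^+$ of sort $u$.  We identify
$0$-vertices with points of depth $0$.

\begin{defi}[Adjacency]\label{def:adjacency}
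For $\alpha\in\{0,1\}$ we define a symmetric relation $E_j^\alpha$ between
$j$-vertices of distinct sorts.  All such pairs belong to $E_r^1$, and none
belongs to $E_r^0$.  Let $j<r$, and let $x,y$ be $j$-vertices of distinct sorts
$u,v$.
\begin{enumerate}[label=\textup{(E\arabic*)}]
  \item If all points of $x\cup y$ are live, then $E_j^\alpha(x,y)$ holds if and
  only if $E_{j+1}^\alpha(x^+,y^+)$ holds.
  \item If some point of $x\cup y$ is blank, or carries a rule that bars $u$ or
  $v$, then $E_j^\alpha(x,y)$ fails.
  \item Otherwise, consider the points of $x\cup y$ that carry a rule.  Such a
  point is \emph{active} if its yield set contains none of the tags of these
  points.  A point with table $\tau$ and probes $\pi_1,\ldots,\pi_{s_j}$
  \emph{accepts} $(x,y)$ if
  \[
    \bigl\{(u,\{l\mid\pi_l\in x^+\}),\ (v,\{l\mid\pi_l\in y^+\})\bigr\}\in\tau.
  \]
  Then $E_j^\alpha(x,y)$ holds if and only if every active point accepts
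  $(x,y)$.
\end{enumerate}
The ordered $K_S$-graph $H^\alpha$ has the linear order $P_0$ as its vertex set
and $E_0^\alpha$ as its edge relation.  Each vertex is coloured by its sort.
\end{defi}

\begin{lem}\label{lem:sections}
The graph $H^1$ has a section, and $H^0$ has none.
\end{lem}

\begin{proof}
Call a family of $j$-vertices, one of each sort, a \emph{$j$-section} if its
members are pairwise related by $E_j^\alpha$.  Let $j<r$.  A $j$-vertex with a
blank point has no neighbours.  A $j$-vertex with a rule that bars $w$ has no
neighbour of sort $w$, and it has no neighbours at all if its own sort is $w$.
Since $|S|\geq2$, all points in a $j$-section are live.  By (E1), applying
$x\mapsto x^+$ to a $j$-section gives a $(j+1)$-section.

Conversely, every $(j+1)$-vertex equals $x^+$ for some $j$-vertex $x$ whose
points are all live.  Hence a $0$-section exists if and only if an $r$-section
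exists, that is, if and only if $\alpha=1$.
\end{proof}

\subsection{The local reset lemma}

For $j<r$ and $X\subseteq P_j$, let $\partial X\subseteq P_{j+1}$ be the set of
all children and probes of points of $X$.  For $j\leq r$, call $X\subseteq P_j$
\emph{small} if $|X|\leq n_j$ and some slot of depth $j$ contains no point of
$X$.  For $j=0$ this agrees with the earlier definition.

\begin{lem}\label{lem:small}
If $j<r$ and $X\subseteq P_j$ is small, then so is $\partial X$.
\end{lem}

\begin{proof}
We have $|\partial X|\leq n_j(b_j+s_j)=n_{j+1}$.  Suppose that $X$ has no point
in the slot $(w,\nu)$.  Then no child of a point of $X$ lies in any of the $b_j$
slots $(w,\nu i)$.  The points of $X$ have at most $n_js_j<b_j$ probes, so one
of these slots also contains no probe.
\end{proof}

Let $g$ be a slot-preserving injection from $\partial X$ into $P_{j+1}$.  Its
\emph{lift} $\widehat g:X\to P_j$ applies $g$ to the children and probes of a
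point, and leaves the slot and the coordinates $t,z$ unchanged.  The lift is
again a slot-preserving injection, and it preserves letters.  Moreover,
$\partial(\widehat g(X))=g(\partial X)$, and the lift of $g^{-1}$ is the inverse
of $\widehat g$.

\begin{defi}[Match]\label{def:match}
Let $\alpha,\alpha'\in\{0,1\}$.  A \emph{$j$-match} from $\alpha$ to $\alpha'$
is a slot-preserving partial map $f$ on $P_j$ with the following properties.
\begin{itemize}
  \item \emph{Order condition.}  In each slot, the partial map that $f$ induces
  on $O_j$ is $\Delta_j$-faithful.
  \item \emph{Edge condition.}  For all $j$-vertices $x,y\subseteq\dom f$ of
  distinct sorts,
  \[
    E_j^\alpha(x,y)\quad\Longleftrightarrow\quad E_j^{\alpha'}(f(x),f(y)).
  \]
\end{itemize}
\end{defi}

A restriction of a match is a match, and the inverse of a match from $\alpha$ to
$\alpha'$ is a match from $\alpha'$ to $\alpha$.  The following lemma is the
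heart of the construction: by giving up one level of depth, a match can be
extended to any small set.

\begin{lem}[Local reset lemma]\label{lem:reset}
Let $j<r$, let $Y\subseteq Y'\subseteq P_j$ with $Y'$ small, and let $g$ be a
$(j+1)$-match from $\alpha$ to $\alpha'$ with domain $\partial Y$.  Then there
is a $j$-match from $\alpha$ to $\alpha'$ with domain $Y'$ that extends
$\widehat g$.
\end{lem}

\begin{proof}
We may assume that $Y'$ is non-empty.  We first extend $\widehat g$ with regard
to the order alone.  We then design one rule, and use it to replace the live
points over whose children $g$ gives no control.

\paragraph{Copying the order.}
Since $|\partial Y'|\leq n_{j+1}$, repeated use of Lemma~\ref{lem:faithful}(i)
extends $g$ to a slot-preserving map $g_1$ with domain $\partial Y'$ that is
$\Delta_j$-faithful in each slot.  By Lemma~\ref{lem:faithful}(ii), applied with
the identity on $W_{j+1}$, it is also $\Delta_j$-faithful on $P_{j+1}$.  Let
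$h_1$ be its lift to $Y'$.

Fix a slot of depth $j$.  The $i$th children of its points all lie in one slot
of depth $j+1$.  Further applications of Lemma~\ref{lem:faithful}(ii) therefore
show that, in this slot, $h_1$ has the form
\begin{equation}\label{eq:blockwise}
  (c,d)\longmapsto(\kappa(c),\kappa_c(d)),
\end{equation}
where $\kappa$ is $\Delta_j$-faithful on $O_{j+1}^{b_j}$ and every $\kappa_c$ is
$\Delta_j$-faithful on $D_j$.

\paragraph{The substitute rule.}
Let $\mathcal V$ be the set of $j$-vertices contained in $Y'$.  Let $w$ be the
sort of a slot that contains no point of $Y'$.  Then no member of $\mathcal V$
has sort $w$.

For each ordered pair of points $p,p'\in Y'$ that have the same slot but lie in
different blocks, choose a child of $p$ that is not a child of $p'$.  There are
at most $s_j$ such pairs.  Hence there is a list
$q_1,\ldots,q_{s_j}\in\partial Y'$, possibly with repetitions, that includes all
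the chosen children.  For $x\in\mathcal V$, put
\[
  I(x):=\{l\mid q_l\in x^+\}.
\]
Suppose that $x,\tilde x\in\mathcal V$ have the same sort and
$x^+\neq\tilde x^+$.  In some slot their points lie in different blocks, and the
child chosen for this pair belongs to $x^+$ but not to $\tilde x^+$.  So the sort
of $x$ and the set $I(x)$ determine $x^+$.  Consequently there is a table
$\tau^*$ such that, for all $x,y\in\mathcal V$ of distinct sorts $u,v$,
\begin{equation}\label{eq:table}
  \{(u,I(x)),(v,I(y))\}\in\tau^*
  \quad\Longleftrightarrow\quad
  E_{j+1}^\alpha(x^+,y^+).
\end{equation}

Let $\Gamma^*$ be the set of tags of the rules carried by points of $Y'$.
Choose a tag $\gamma^*$ that lies neither in $\Gamma^*$ nor in the yield set of
any of these rules.  This is possible because at most $n_j+n_j^2$ tags are
excluded.  Put $\rho^*:=(w,\gamma^*,\Gamma^*,\tau^*)$.

\paragraph{Resetting fresh points.}
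Call a point of $Y'$ \emph{fresh} if its block contains no point of $Y$.  Put
$h(p):=h_1(p)$ for every point $p\in Y'$ that is not fresh.  In particular, $h$
extends $\widehat g$.

The fresh points of one block are sent by $h_1$ into a single block.  Move their
images within that block by Lemma~\ref{lem:relocation}, and let $h$ send each
fresh point to its moved image.  We prescribe the labels as follows.  An image
that carries a rule keeps its rule and its probes.  An image that is live
receives the rule $\rho^*$ and the probes $g_1(q_1),\ldots,g_1(q_{s_j})$.  Blank
images remain blank.

This replaces some of the maps $\kappa_c$ in~\eqref{eq:blockwise} by their
compositions with $\Delta_j$-faithful maps.  By Lemma~\ref{lem:faithful}(ii),
$h$ satisfies the order condition.

\paragraph{The edge condition.}
Let $x,y\in\mathcal V$ have distinct sorts $u,v$.  Then $w\notin\{u,v\}$.  Since
relocation does not change children,
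\[
  h(x)^+=g_1(x^+)\qquad\text{and}\qquad h(y)^+=g_1(y^+).
\]
If $p\in x\cup y$ carries a rule, then $h(p)$ carries the same rule, and its
probes are the $g_1$-images of the probes of $p$.  As $g_1$ is injective, $p$
accepts $(x,y)$ if and only if $h(p)$ accepts $(h(x),h(y))$.  There are four
cases.
\begin{enumerate}[label=\textup{(\roman*)}]
  \item \emph{Clause \textup{(E2)} applies to $(x,y)$.}  Blanks and rules are
  preserved by $h$, so (E2) also applies to $(h(x),h(y))$.  Neither pair is
  adjacent.

  \item \emph{Clause \textup{(E3)} applies to $(x,y)$.}  It also applies to
  $(h(x),h(y))$, because the only additional rule that can occur is $\rho^*$,
  which bars neither $u$ nor $v$.  Some point of $x\cup y$ carries a rule, and
  its tag lies in $\Gamma^*$.  Thus the images of fresh live points are
  inactive.  Since $\gamma^*$ lies in none of the original yield sets, a point
  that carries a rule is active if and only if its image is.  The active points
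  therefore correspond under $h$ and give the same verdicts.

  \item \emph{All points of $x\cup y$ are live, and at least one is fresh.}  By
  (E1), $E_j^\alpha(x,y)$ is equivalent to $E_{j+1}^\alpha(x^+,y^+)$.  The images
  of the fresh points carry $\rho^*$, and all other images are live.  Hence (E3)
  applies to $(h(x),h(y))$, and the images of the fresh points are active because
  $\gamma^*\notin\Gamma^*$.  Their probes $g_1(q_l)$ lie in $h(x)^+$ exactly for
  $l\in I(x)$, and in $h(y)^+$ exactly for $l\in I(y)$.  By~\eqref{eq:table},
  they accept if and only if $E_{j+1}^\alpha(x^+,y^+)$ holds.

  \item \emph{All points of $x\cup y$ are live, and none is fresh.}  Each of
  them has the same children as a point of $Y$, so $x^+,y^+\subseteq\partial Y$.
  Clause (E1) applies to both pairs, and the edge condition for $g$ gives the
  required equivalence.
\end{enumerate}
Thus $h$ is a $j$-match.
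\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hiding}]
The assertion about sections is Lemma~\ref{lem:sections}.  Let $Z_j$ consist of
the maps $f:X\to P_0$, with $X\subseteq P_0$ small, that arise by lifting $j$
times a $j$-match from $1$ to $0$ with domain $\partial^jX$.  The empty map is
an $r$-match, and restrictions of matches are matches.  This gives the
restriction condition.

Let $f\in Z_{j+1}$ have domain $X$ and arise from the match $g$, and let
$X'\supseteq X$ be small.  By Lemma~\ref{lem:small}, $\partial^jX'$ is small.
Lemma~\ref{lem:reset}, applied to $Y=\partial^jX$ and $Y'=\partial^jX'$, yields a
$j$-match that extends $\widehat g$.  Lifting it $j$ times gives a member of
$Z_j$ that has domain $X'$ and extends $f$.  This is the forth condition.

For the back condition, note that $f^{-1}$ arises in the same way from $g^{-1}$,
which is a match from $0$ to $1$ with domain $\partial^{j+1}f(X)$.  Apply the
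preceding argument to $f^{-1}$ and invert the result.  The new domain is small
because all these maps are injective and preserve sorts.

Finally, a member of $Z_0$ preserves sorts, preserves the order by the order
condition, and preserves adjacency and non-adjacency by the edge condition.
Taking $X'=X$ above shows that $Z_{j+1}\subseteq Z_j$.  Hence every $Z_j$
consists of partial isomorphisms.
\end{proof}

\section{Homomorphism preservation theorem}\label{sec:hpt}

Theorem~\ref{thm:hiding} allows many more vertices than there are sorts, as long
as one sort is omitted.  This is what makes it applicable to sparse patterns,
where a single vertex will hold data of many sorts.  We first carry out this
transfer, and then combine it with the finite basis.

\subsection{From cliques to arbitrary patterns}

A \emph{bramble} of a graph $G$ is a family of non-empty connected vertex sets,
any two of which intersect or are joined by an edge.  We use the following half
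of the duality theorem of Seymour and Thomas~\cite{SeymourThomas1993}: if
$\tw(G)\geq k$, then $G$ has a bramble such that every set of at most $k$
vertices is disjoint from some member.

\begin{thm}[Hidden section]\label{thm:pattern}
Let $k\geq1$ and $r\geq0$, and let $G$ be a graph with $\tw(G)\geq k$.  There
are ordered $G$-graphs $X^1,X^0$ such that $X^1$ has a section, $X^0$ has none,
and $X^1\equiv_r^kX^0$.
\end{thm}

\begin{proof}
Let $S$ be a bramble as above.  It has at least two members because $k\geq1$.
Apply Theorem~\ref{thm:hiding} with the members of $S$ as sorts and with
$m:=k|S|$.

\paragraph{The graphs.}
For $v\in V(G)$, put $S_v:=\{\beta\in S\mid v\in\beta\}$.  The vertices of colour
$v$ in $X^\alpha$ are the pairs $(v,a)$ such that $a$ assigns to each
$\beta\in S_v$ a vertex of sort $\beta$ in $H^\alpha$, and $\im a$ is a clique.
Two vertices $(u,a)$ and $(v,a')$ are adjacent if $uv$ is an edge of $G$ and
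$\im a\cup\im a'$ is a clique of $H^\alpha$.  In that case $a$ and $a'$ agree on
$S_u\cap S_v$, since no edge joins two vertices of the same sort.  Order the
vertices first by colour and then lexicographically by the values of $a$, using
fixed orders on $V(G)$ and $S$.

\paragraph{Sections.}
Restricting a section of $H^1$ to the sets $S_v$ gives a section of $X^1$.
Suppose that $v\mapsto(v,a_v)$ is a section of $X^0$.  Each $\beta\in S$ is
connected, so the vertex $x_\beta:=a_v(\beta)$ does not depend on the choice of
$v\in\beta$.  Distinct $\beta,\beta'\in S$ share a vertex or are joined by an
edge.  In either case $x_\beta$ and $x_{\beta'}$ lie in a common clique.  Thus
$\beta\mapsto x_\beta$ is a section of $H^0$, which is impossible.

\paragraph{The game.}
The \emph{support} of a set of vertices $(v,a)$ is the union of the sets $\im a$.
The support of at most $k$ vertices is small: it has at most $k|S|$ elements, and
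it omits every sort $\beta$ that is disjoint from the set of their colours.

Duplicator maintains the following invariant in the $k$-pebble game.  With $j$
rounds left, there is $f\in Z_j$ whose domain is the support of the pebbled
vertices of $X^1$, and each pebbled vertex $(v,a)$ of $X^1$ is matched with
$(v,f\circ a)$.  Initially $f$ is empty.  When a pair of pebbles is lifted,
restrict $f$ accordingly.  If Spoiler then pebbles $(v,a)$ in $X^1$, the forth
condition extends $f$ to some $f'\in Z_{j-1}$ whose domain is the new support.
Duplicator answers with $(v,f'\circ a)$, which is a vertex of $X^0$ because $f'$
is a partial isomorphism.  A move in $X^0$ is answered in the same way by the
back condition.

Equality, order, and adjacency between pebbled vertices are determined by their
colours and by the same relations on the support.  Every position that satisfies
the invariant is therefore a partial isomorphism, and Duplicator wins.
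\end{proof}

\subsection{Proof of the homomorphism preservation theorem}

\begin{thm}[Equi-variable homomorphism preservation]\label{thm:main}
Let $k\geq1$, and let $\varphi$ be an order-invariant sentence with $k$
variables.  Over finite $\sigma$-structures, the following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
  \item $\varphi$ is preserved under homomorphisms;
  \item $\varphi$ is equivalent to an existential-positive sentence with $k$
  variables.
\end{enumerate}
Moreover, every member of a basis of $\varphi$ has treewidth less than $k$.
\end{thm}

\begin{proof}
We begin with the last assertion.  Let $\mathcal B$ be a basis of $\varphi$, and
suppose that some $\C\in\mathcal B$ has $\tw(\C)\geq k$.  Apply
Theorem~\ref{thm:pattern} to the Gaifman graph of $\C$, with
$r:=\max\{1,\qr(\varphi)\}$.  As $X^1$ is non-empty and $k,r\geq1$, the graph
$X^0$ is non-empty.  Lemma~\ref{lem:coloured} gives the chain
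\[
  \C\longrightarrow X^1[\C]\equiv_r^kX^0[\C]\longrightarrow\C,
\]
where the equivalence again takes the orders into account.  Hence
$X^0[\C]\models\varphi$, so $\C'\to X^0[\C]$ for some $\C'\in\mathcal B$.  Then
$\C'\to\C$, which forces $\C'=\C$.  Since $\C$ is a core,
Lemma~\ref{lem:coloured}(ii) yields a section of $X^0$.  This contradicts the
choice of $X^0$.

Now assume (i).  By Corollary~\ref{cor:basis}, $\varphi$ has a basis
$\mathcal B$, and all its members have treewidth less than $k$.
Proposition~\ref{prop:canonical} gives, for each $\C\in\mathcal B$, an
existential-positive sentence with $k$ variables that expresses the existence of
a homomorphism from $\C$.  Written with the same $k$ variables, these sentences
have a disjunction that is equivalent to $\varphi$.  The empty disjunction is
read as $\bot$.  This proves (ii).  The converse holds because
existential-positive sentences are preserved under homomorphisms.
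\end{proof}

\begin{rem}\label{rem:graphs}
If $\C$ is a graph, then $X[\C]$ is just the graph $X$ without its colours.  All
structures used in Corollary~\ref{cor:basis} and Theorem~\ref{thm:main} are then
graphs.  Both results therefore remain true when invariance, preservation, and
equivalence are required only over finite non-empty graphs.
\end{rem}

\subsection{Exact numbers of variables}

A sentence that defines a class of $\sigma$-structures correctly under every
order is order-invariant.  The preservation theorem therefore determines the
number of variables needed for every union of conjunctive queries.

\begin{cor}\label{cor:queries}
Let $\psi$ be a satisfiable existential-positive sentence with basis
$\mathcal B$.  The least $k\geq1$ such that some first-order sentence over
$\sigma\cup\{<\}$ with $k$ variables is equivalent to $\psi$ on finite ordered
structures is
\[
  1+\max\{\tw(\C)\mid\C\in\mathcal B\}.
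\]
In particular, if $\psi$ expresses the existence of a homomorphism from a fixed
structure with core $\C$, then this number is $\tw(\C)+1$.
\end{cor}

\begin{proof}
The upper bound is Proposition~\ref{prop:canonical}.  Any sentence equivalent to
$\psi$ on ordered structures is order-invariant and has $\mathcal B$ as a basis,
so Theorem~\ref{thm:main} gives the lower bound.  In the special case,
$\{\C\}$ is a basis.
\end{proof}

\begin{cor}\label{cor:subgraph}
For every graph $G$ with at least one edge, coloured subgraph isomorphism for $G$
is definable on finite ordered $G$-graphs with $\tw(G)+1$ variables, and not
with $\tw(G)$ variables.  For $k\geq2$, the existence of a $k$-clique is
definable on finite ordered graphs with $k$ variables, and not with $k-1$.
\end{cor}

\begin{proof}
A section is a homomorphism from $G$, with each vertex coloured by itself.  The
first upper bound thus follows from Proposition~\ref{prop:canonical}, and the
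second is immediate.  Theorem~\ref{thm:pattern}, applied for every $r$, gives the
first lower bound.  For the second, take $G=K_k$, which has treewidth $k-1$, and
forget the colours.  A $K_k$-graph contains a clique of $k$ vertices if and only
if it has a section.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

For homomorphism-preserved properties of finite structures, the number of
variables needed in first-order logic with a linear order equals the number
needed in existential-positive logic without one.  Disjoint copies reduce the
problem to finitely many cores, and local resets hide any core whose treewidth
reaches the number of variables.  Two questions are left open.  By
Corollary~\ref{cor:basis} and Proposition~\ref{prop:canonical}, a
homomorphism-preserved order-invariant sentence of rank $r\geq1$ also has an
existential-positive equivalent of rank at most $r$, but we do not know whether
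a single equivalent can always meet both bounds.  Furthermore, our strategy
preserves only the order and short distances.  It does not apply to built-in
arithmetic, and so it does not settle the circuit conjecture of Li, Razborov,
and Rossman.

\begin{thebibliography}{LRR17}

\bibitem[BC19]{BovaChen2019}
S.~Bova and H.~Chen.
\newblock How many variables are needed to express an existential positive
query?
\newblock \emph{Theory of Computing Systems}, 63:1573--1594, 2019.

\bibitem[Daw05]{Dawar2005}
A.~Dawar.
\newblock How many first-order variables are needed on finite ordered
structures?
\newblock In \emph{We Will Show Them: Essays in Honour of Dov Gabbay}, volume~1,
pages 489--520. College Publications, 2005.

\bibitem[Din26]{Ding2026}
Y.~Ding.
\newblock Preservation and definability for the fluted fragment.
\newblock arXiv:2607.12970, 2026.

\bibitem[DKV02]{DalmauKolaitisVardi2002}
V.~Dalmau, Ph.~G. Kolaitis, and M.~Y. Vardi.
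\newblock Constraint satisfaction, bounded treewidth, and finite-variable
logics.
\newblock In \emph{CP 2002}, LNCS 2470, pages 310--326. Springer, 2002.

\bibitem[GR99]{GradelRosen1999}
E.~Gr\"adel and E.~Rosen.
\newblock On preservation theorems for two-variable logic.
\newblock \emph{Mathematical Logic Quarterly}, 45:315--325, 1999.

\bibitem[H{\aa}s86]{Hastad1986}
J.~H{\aa}stad.
\newblock Almost optimal lower bounds for small depth circuits.
\newblock In \emph{STOC 1986}, pages 6--20, 1986.

\bibitem[He15]{He2015}
Y.~He.
\newblock $k$ variables are needed to define $k$-Clique in first-order logic.
\newblock arXiv:1501.04572, 2015.

\bibitem[Imm82]{Immerman1982}
N.~Immerman.
\newblock Upper and lower bounds for first order expressibility.
\newblock \emph{Journal of Computer and System Sciences}, 25:76--98, 1982.

\bibitem[Lib04]{Libkin2004}
L.~Libkin.
\newblock \emph{Elements of Finite Model Theory}.
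\newblock Springer, 2004.

\bibitem[LRR17]{LiRazborovRossman2017}
Y.~Li, A.~Razborov, and B.~Rossman.
\newblock On the $\mathrm{AC}^0$ complexity of subgraph isomorphism.
\newblock \emph{SIAM Journal on Computing}, 46:936--971, 2017.

\bibitem[Mar10]{Marx2010}
D.~Marx.
\newblock Can you beat treewidth?
\newblock \emph{Theory of Computing}, 6:85--112, 2010.

\bibitem[Ros08a]{Rossman2008}
B.~Rossman.
\newblock Homomorphism preservation theorems.
\newblock \emph{Journal of the ACM}, 55(3), article 15, 2008.

\bibitem[Ros08b]{RossmanClique2008}
B.~Rossman.
\newblock On the constant-depth complexity of $k$-clique.
\newblock In \emph{STOC 2008}, pages 721--730, 2008.

\bibitem[Ros12]{Rossman2012}
B.~Rossman.
\newblock A tight upper bound on the number of variables for average-case
$k$-clique on ordered graphs.
\newblock In \emph{WoLLIC 2012}, pages 282--290, 2012.

\bibitem[Ros17]{Rossman2017}
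B.~Rossman.
\newblock An improved homomorphism preservation theorem from lower bounds in
circuit complexity.
\newblock In \emph{ITCS 2017}, 2017. arXiv:1612.08192.

\bibitem[Ros25]{Rossman2025}
B.~Rossman.
\newblock Equi-rank homomorphism preservation theorem on finite structures.
\newblock In \emph{CSL 2025}, LIPIcs 326, article 6, 2025.

\bibitem[Rst21]{Rosenthal2021}
G.~Rosenthal.
\newblock Beating treewidth for average-case subgraph isomorphism.
\newblock \emph{Algorithmica}, 83:2521--2551, 2021.

\bibitem[ST93]{SeymourThomas1993}
P.~D. Seymour and R.~Thomas.
\newblock Graph searching and a min-max theorem for tree-width.
\newblock \emph{Journal of Combinatorial Theory, Series B}, 58:22--33, 1993.

\end{thebibliography}
\end{document}
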